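# Travelling waves in the ASEP conditioned on a low current

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the asymmetric simple exclusion process on a ring, conditioned on a lower than typical current. For every asymmetry, and for a set of driving strengths containing all those of Schütz's duality theorem, we write the principal eigenvectors as explicit sums of positive terms. For weak asymmetry we deduce the travelling-wave conjecture of Bodineau and Derrida, for every field, density and low current. The optimal time-periodic history is unique up to translation. It is flat exactly up to the threshold of linear instability, and it is an elliptic travelling wave beyond it. The conditioned particle system follows this history from any initial distribution.

## 1 Introduction

Place $N$ particles on a ring of $L$ sites, at most one per site. Each particle jumps to the right at rate $q>1$ and to the left at rate $q^{-1}$, provided that the target site is empty. This is the asymmetric simple exclusion process (ASEP). Its invariant measure is uniform, so its typical density profile is flat. We ask what it looks like when its current stays below the typical value for a long time.

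For weak asymmetry, $\ln q=O(1/L)$, macroscopic fluctuation theory turns this question into a variational problem over space-time profiles [2, 3]. Bodineau and Derrida [4] found the current at which the flat profile becomes linearly unstable, and proposed that a travelling wave is optimal beyond it. They noted that their analysis could not exclude an earlier, first-order transition. Numerical work supports their picture [8, 13]. Simon [15] recovered the threshold and the elliptic integrals from the Bethe ansatz. He assumed that the Bethe roots condense on finitely many cuts, and chose the cuts with the help of numerics. We know of no earlier proof that the threshold is sharp or that the wave is globally optimal.

On the lattice, Belitsky and Schütz [1] found a shock measure that performs a random walk under the conditioned dynamics. Schütz [14] extended this to $K$ shocks, using intertwining relations of Pasquier and Saleur [12]. His travelling-wave theorem concerns special initial measures and discrete driving strengths $s_K$. It reduces the evolution to a conditioned $K$-particle system, and does not determine the profile that eventually emerges.

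Here we determine the long-time limit in that theorem. For weak asymmetry we then remove both restrictions and identify the profile. The key observation is that the Bethe roots of the principal eigenvector are real and so far apart that every Bethe amplitude is positive. The stationary conditioned measure is therefore a marginal of a probability measure in which each particle carries two roots as marks. Exchanging neighbouring marks gives closed macroscopic equations, which we solve.

Several tools are borrowed. Constructing roots by convexity is the method of Yang and Yang [16]. For the attractive Bose gas, Flassig, Franca and Pritzel [9] observed a minimal spacing of the roots and related it to the Douglas–Kazakov transition [5]. We use conformal maps as in Marchenko and Ostrovskii [11], an equation of Dubrovin's type [7], the uniqueness argument for constrained equilibrium measures [6], and the entropy method [10].

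## 2 Definitions and notation

### 2.1 The weighted generator

Let $1\le N\le L-1$. A configuration is described by occupation numbers $\eta(k)$, $k\in\mathbb Z/L\mathbb Z$, or by positions $x_1<\dots<x_N<x_1+L$. Let $J_k(t)$ be the net number of jumps from $k$ to $k+1$ up to time $t$, and let $J=\sum_kJ_k$.

Conditioning with *driving strength* $s$ means weighting the law $\mathbb P$ of the process by $e^{sJ}$. Put $\alpha=qe^s$ and $b(\eta)=\sum_k\eta(k)(1-\eta(k+1))$. Then $\mathbb E_\eta[e^{sJ(t)}f(\eta_t)]=e^{tM}f(\eta)$, where
$$
Mf(\eta)=\sum_k\big[\alpha\,\eta(k)(1-\eta(k+1))+\alpha^{-1}\eta(k+1)(1-\eta(k))\big]f(\eta^{k,k+1})-(q+q^{-1})\,b(\eta)f(\eta). \tag{1}
$$
Here $\eta^{k,k+1}$ is $\eta$ with the two sites exchanged. Transposing $M$ replaces $\alpha$ by $\alpha^{-1}$. We write $\lambda$ for the principal eigenvalue of $M$, and set $\varepsilon=\ln q$ and $s_K=-2K\varepsilon/L$.

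### 2.2 Weak asymmetry

The weakly asymmetric limit is
$$
q=e^{E/L},\qquad \alpha=e^{h_L/L},\qquad h_L\to h\in(-E,E),\qquad N/L\to\bar\rho\in(0,1). \tag{2}
$$
Thus $s=(h_L-E)/L$. We write $\chi=\rho(1-\rho)$, $\bar\chi=\bar\rho(1-\bar\rho)$ and $a=1-2\bar\rho$. Integrals in $x$ are over $\mathbb R/\mathbb Z$. The empirical density and current are
$$
\rho^L_t(\varphi)=\frac1L\sum_k\varphi(k/L)\,\eta_{L^2t}(k),\qquad J^L_t(\varphi)=\frac1{L^2}\sum_k\varphi(k/L)\,J_k(L^2t).
$$
In these units the typical current is $2E\bar\chi$.

A *history* is a smooth pair $(\rho,j)(x,t)$ with $0<\rho<1$, $\int\rho\,dx=\bar\rho$ and $\partial_t\rho+\partial_xj=0$. The functional to be maximized in [4] is, in our units,
$$
\mathcal A_h^T(\rho,j)=\frac1T\int_0^T\!\!\int\Big[(h-E)j-\frac{(j+\partial_x\rho-2E\chi)^2}{4\chi}\Big]dx\,dt. \tag{3}
$$
For a time-periodic history, $\mathcal A_h$ denotes the average over a period.

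### 2.3 The wave

We define a number $\Lambda=\Lambda(E,h)$ and a history
$$
\rho(x,t)=\rho_*(x-vt),\qquad j=c+v\rho,
$$
which we call *the wave*. Its mean current is $\bar\jmath(h)=c+v\bar\rho$.

In the *flat regime*
$$
(E^2-h^2)\bar\chi\le\pi^2 \tag{4}
$$
we set $\rho_*=\bar\rho$, $v=0$, $c=2h\bar\chi$ and $\Lambda=(h^2-E^2)\bar\chi$.

Otherwise we are in the *elliptic regime*. For $-E\le e_1<e_2<e_3<e_4\le E$ put
$$
R(z)=\prod_i(z-e_i),\qquad v=\frac12\sum_ie_i,\qquad \langle f\rangle=2\int_{e_2}^{e_3}\frac{f(y)\,dy}{\sqrt{|R(y)|}}.
$$
We shall show that the equations
$$
\langle1\rangle=1,\qquad\langle y\rangle=v-ah,\qquad R(\pm E)\big\langle(\pm E-y)^{-1}\big\rangle^2=(aE\mp h)^2 \tag{5}
$$
have exactly one solution. With this solution, set
$$
\Lambda=\tfrac12\langle y^2-vy\rangle+\tfrac14\Big(\sum_{i<k}e_ie_k-v^2\Big). \tag{6}
$$
Let $d(x)$ solve $d''=R'(d)/2$ with $d(0)=e_2$ and $d'(0)=0$. It has period $\langle1\rangle=1$. Let $w(z)=w_0+w_1z$ be the affine function with $w(\pm E)=(h\mp aE)/\langle(\pm E-y)^{-1}\rangle$. Then
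$$
\rho_*=\frac12+\frac{w(d)-d'}{2(E^2-d^2)},\qquad c=\frac{w_1-v}2. \tag{7}
$$

Finally, consider path laws $\mathbb Q_L$ on macroscopic time intervals $[0,T]$ with $T=T_L\to\infty$. We say that $\mathbb Q_L$ *follows the wave* if the following holds for each $\tau>0$ and each finite set of modes $\varphi_n(x)=e^{2\pi inx}$. Choose $t_0$ uniformly in $[0,T-\tau]$. Then there is a random translate $(\rho,j)$ of the wave such that
$$
\rho^L_{t_0+t}(\varphi_n)-\int\varphi_n\,\rho(x,t)\,dx\to0,\qquad J^L_{t_0+t}(\varphi_n)-J^L_{t_0}(\varphi_n)-\int_0^t\!\!\int\varphi_n\,j\,dx\,dt'\to0
$$
in probability, uniformly in $t\in[0,\tau]$.

## 3 Results

We first recall Theorem 2 of [14]. Write $M_{N,K}$ for (1) with $N$ particles and $s=s_K$. For a set $\mathbf x$ of $K\le N$ sites in $\{1,\dots,L\}$, the shock-antishock measure is
$$
\mu_{\mathbf x}(\eta)=\prod_{i=1}^K\eta(x_i)\,q^{\sum_l[2(x_i-l)/L+\operatorname{sgn}(l-x_i)]\eta(l)}.
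$$
The theorem states that
$$
\mu_{\mathbf x}\,e^{tM_{N,K}}=\sum_{\mathbf x'}e^{tM_{K,N}}(\mathbf x,\mathbf x')\,\mu_{\mathbf x'}. \tag{8}
$$

For $y,y'\in[-1,1]$ define
$$
\xi(y)=\frac{1+y\tanh(\varepsilon/2)}{1-y\tanh(\varepsilon/2)},\qquad\zeta(y)=\frac{\xi(y)}\alpha,\qquad\kappa(y,y')=\frac{1-yy'}{y-y'}\tanh\varepsilon, \tag{9}
$$
with $\kappa(1,1)=\kappa(-1,-1)=0$.

**Theorem 1.** *Let $q>1$ and $s=s_K$, where either $K\in\{1,\dots,L-1\}$, or $K$ is real and $N-1<K<L-N+1$. There are marks $y_1,\dots,y_N\in[-1,1]$ with*
$$
\zeta(y_i)^L=\prod_{l\ne i}\frac{1+\kappa(y_i,y_l)}{1-\kappa(y_i,y_l)}, \tag{10}
$$
*such that the marks in $(-1,1)$ have the form $\tanh u_i$ with $|u_i-u_l|>\varepsilon$ for $i\ne l$. For each of the $N!$ orderings $\mathbf y$ of the marks, the weight*
$$
W(\mathbf x,\mathbf y)=\prod_{i<l}\big(1+\kappa(y_i,y_l)\big)\prod_i\zeta(y_i)^{x_i} \tag{11}
$$
*is positive. The principal right and left eigenvectors of $M$ and its principal eigenvalue are*
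$$
\psi=\sum_{\mathbf y}W(\cdot,\mathbf y),\qquad\tilde\psi=\sum_{\mathbf y}\frac1{W(\cdot,\mathbf y)},\qquad\lambda=\sum_i\big(\xi(y_i)+\xi(y_i)^{-1}-q-q^{-1}\big). \tag{12}
$$

*Remark 1.* Under $e^{tM}$ every initial measure converges, after normalization, to a multiple of $\tilde\psi$. For integer $K$ with $K<N\le L-K$, exactly $N-K$ marks equal $1$. Grouping the terms of (12) by the positions of the other $K$ marks gives $\tilde\psi_{N,K}\propto\sum_{\mathbf x}\tilde\psi_{K,N}(\mathbf x)\mu_{\mathbf x}$. This is the long-time limit of (8), with explicit weights.

The next two theorems are our main results. They hold for all $E>0$, $|h|<E$ and $0<\bar\rho<1$.

**Theorem 2.**

*(a) The wave is a well-defined history. Its profile is constant if and only if (4) holds.*

*(b) Every history satisfies $\mathcal A_h^T\le\Lambda+2E/T$. Every time-periodic history satisfies $\mathcal A_h\le\Lambda$, with equality if and only if it is a translate of the wave.*

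*(c) We have $\partial_h\Lambda=\bar\jmath$, and $\bar\jmath$ is a continuous increasing bijection from $(-E,E)$ onto $(-2E\bar\chi,2E\bar\chi)$.*

**Theorem 3.** *Take the limit (2), with arbitrary initial distributions and an arbitrary sequence $T=T_L\to\infty$.*

*(a) Both $L\lambda$ and $Z_L(h_L):=(LT)^{-1}\ln\mathbb E\,e^{sJ(L^2T)}$ converge to $\Lambda$.*

*(b) The law $\mathbb P$, weighted by $e^{sJ(L^2T)}$ and normalized, follows the wave.*

*(c) The law $\mathbb P$ conditioned on $A_L=\{J^L_T(1)\le\bar\jmath(h)T\}$ follows the wave, and*
$$
(LT)^{-1}\ln\mathbb P(A_L)\to\Lambda+(E-h)\,\bar\jmath(h).
$$

*Remark 2.* The optimal profile for a current $\bar\jmath$ is thus non-constant exactly when $\bar\jmath^{\,2}<4\bar\chi(E^2\bar\chi-\pi^2)$. This is the threshold of [4], where time runs half as fast. For $\bar\rho=\frac12$, $h=0$ and $E>2\pi$, the profile is a translate of $\frac12(1+k\operatorname{sn}(Ex,k))$, where $4\mathsf K(k)=E$ and $\mathsf K$ is the complete elliptic integral.

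*Remark 3.* The excluded range $|h|\ge E$ is elementary: completing the square in $j$ and using the concavity of $\chi$ shows that the flat history maximizes $\mathcal A_h$. Theorem 1 holds at any asymmetry, but we make no claim about macroscopic profiles at fixed $q$.

## 4 Proofs

### 4.1 Proof of Theorem 1

For integer $K$, give $n_+=\max(N-K,0)$ marks the value $1$ and $n_-=\max(N+K-L,0)$ marks the value $-1$. For non-integer $K$ let $n_\pm=0$. Equation (10) holds for these marks: both sides equal $q^{2K}$ at $y_i=1$, and $q^{-2(L-K)}$ at $y_i=-1$.

Put $n=N-n_+-n_-$ and $K'=K+n_+-n_-$. The pair $(n,K')$ is one of $(N,K)$, $(K,N)$, $(L-K,L-N)$ and $(L-N,L-K)$. The second case is the exchange of $N$ and $K$ in (8). In every case $n-1<K'<L-n+1$.

For the remaining marks $\tanh u_1,\dots,\tanh u_n$, equation (10) becomes
$$
L\ln\frac{\cosh(u_i+\varepsilon/2)}{\cosh(u_i-\varepsilon/2)}+(2K'-L)\varepsilon=\sum_{l\ne i}\ln\frac{\sinh(u_i-u_l+\varepsilon)}{\sinh(u_i-u_l-\varepsilon)}. \tag{13}
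$$
Write the left side as $V'(u_i)$ and the summand as $G'(u_i-u_l)$. Then (13) is the critical point equation of
$$
Y(u)=\sum_iV(u_i)-\sum_{i<l}G(u_l-u_i)\qquad\text{on }\{u_{i+1}-u_i\ge\varepsilon\text{ for all }i\}.
$$
The function $V'$ is increasing. On $(\varepsilon,\infty)$ the function $G'$ decreases from $+\infty$ to $2\varepsilon$, and it is integrable at $\varepsilon$. So $Y$ is continuous and strictly convex. Moreover,
$$
Y(u)\ge2\varepsilon\big(\min(K',L-K')-(n-1)\big)\sum_i|u_i|-C.
$$
Hence $Y$ has a unique minimum. It lies in the interior, since inward derivatives at the boundary equal $-\infty$. This solves (10). The spacing gives $|\kappa|<1$ for every pair of marks, so $W>0$.

By (10), $W$ is unchanged when the first pair $(x_1,y_1)$ is moved to the end as $(x_1+L,y_1)$. It is therefore a function of the marked configuration on the ring. Multiplying the equations (10) gives $\prod_i\zeta(y_i)=1$, so $W$ is translation invariant.

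To check $M\psi=\lambda\psi$, label the particles so that $x_N+1<x_1+L$. If blocked jumps were allowed, each term of $\psi$ would satisfy this equation. Two adjacent particles with marks $y,y'$ add blocked jumps. Their contribution is a factor symmetric in $y,y'$ times
$$
(1+\kappa(y,y'))\big[1+\xi(y)\xi(y')-(q+q^{-1})\xi(y')\big].
$$
By (9), the bracket is a symmetric factor times $y-y'-(1-yy')\tanh\varepsilon$. It vanishes if $y=y'=\pm1$. Otherwise the contribution is a symmetric factor times $(y-y')(1-\kappa^2)$, and it cancels when the two marks are exchanged. Thus $M\psi=\lambda\psi$, and positivity identifies $\lambda$ as the principal eigenvalue.

The marks $-y_i$ solve (10) for $\alpha^{-1}$. They have the weight $\prod_{i<l}(1-\kappa(y_i,y_l)^2)/W$, whose numerator does not depend on the ordering. This gives $\tilde\psi$. ∎

### 4.2 The marked measure

From now on we work in the limit (2). We choose integers $K$ with $h_L^*:=E(1-2K/L)\to h$. Unless stated otherwise, $M,\lambda,\psi,\tilde\psi$ refer to $s_K$. We multiply all marks by $E$, so that they lie in $[-E,E]$ and $\ln\xi(y)=y/L+O(L^{-3})$. From (11),
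$$
|\ln\psi(\eta)-\ln\psi(\eta')|\le2EL\qquad\text{for all }\eta,\eta', \tag{14}
$$
and likewise for $\tilde\psi$.

Give each particle a first mark $y$ and a second mark $\tilde y$, with joint law
$$
\Pi(\mathbf x,\mathbf y,\tilde{\mathbf y})\propto W(\mathbf x,\mathbf y)/W(\mathbf x,\tilde{\mathbf y}).
$$
The marginal of $\eta$ is $\nu^*\propto\psi\tilde\psi$. It is invariant for the Markov generator $\mathcal L^*=\psi^{-1}(M-\lambda)\psi$. Under $\mathcal L^*$, a particle with first mark $y$ makes its allowed right and left jumps at the rates $\Pi[\xi(y)^{\pm1}\mid\eta]\in[q^{-1},q]$.

Call a sequence of probability measures $\nu=F\nu^*$ *regular* if
$$
\sum_k\sum_\eta\nu^*(\eta)\,|F(\eta^{k,k+1})-F(\eta)|\to0.
$$
Let $\omega_k\in\{\emptyset\}\sqcup[-E,E]^2$ be the content of site $k$. We write $\mathbf E$ for expectation under $F\Pi$ and under its limits.

**Lemma 1.** *Let $\nu$ be regular and translation invariant. Every subsequence has a further subsequence along which, jointly in law for continuous $\varphi$ and $\Phi$,*
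$$
\frac1L\sum_k\varphi(k/L)\,\Phi(\omega_{k+1},\dots,\omega_{k+r})\to\int\varphi(x)\,\Gamma_x^{\otimes r}(\Phi)\,dx. \tag{15}
$$
*Here $\Gamma_x=(1-\rho(x))\delta_\emptyset+\rho(x)\,\gamma_x\otimes\tilde\gamma_x$ is random, and $\gamma_x,\tilde\gamma_x$ are probability measures with means $m(x),\tilde m(x)$. Almost surely, $\rho$ and all moments of $\gamma,\tilde\gamma$ are smooth, $0<\rho<1$, and*
$$
\rho'=\chi\,(m-\tilde m), \tag{16}
$$
$$
\partial_x\gamma(f)=\gamma(yf)-m\gamma(f)-\rho\iint\frac{f(y)-f(y')}{y-y'}(E^2-yy')\,\gamma(dy)\gamma(dy')\qquad(f\in C^1). \tag{17}
$$
*The pair $(\tilde\gamma,\tilde m)$ satisfies (17) with $-\partial_x$ in place of $\partial_x$. Furthermore,*
$$
\int\rho\,dx=\bar\rho,\qquad\int m\,dx=h,\qquad\int\rho m\,dx=h\bar\rho, \tag{18}
$$
$$
(E^2-y^2)\int\rho(x)\gamma_x(dy)\,dx=\vartheta(y)\,dy\quad\text{with }0\le\vartheta\le1,\qquad L\lambda\to-\int\vartheta\,dy. \tag{19}
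$$

*Proof. Step 1: an exchange identity.* Consider three involutions on the bond $(k,k+1)$. If exactly one site is occupied, $\sigma^0$ moves the particle, with its marks, to the other site. If both are occupied, $\sigma^1$ exchanges their first marks and $\sigma^2$ their second marks. In all other cases they act trivially.

Put $\theta=(\Pi-\Pi\circ\sigma)/(\Pi+\Pi\circ\sigma)$. For $\sigma^1$, with marks $y,y'$ at $k,k+1$, formula (11) gives $\theta=(\kappa-\delta)/(1-\kappa\delta)$, where $\delta=(\xi(y)-\xi(y'))/(\xi(y)+\xi(y'))$. Since $|\kappa|<1$, we have uniformly
$$
L\theta^0=\mp\tfrac12(y-\tilde y)+o(1),\qquad L\theta^1=(1+o(1))\frac{E^2-yy'}{y-y'}-\tfrac12(y-y')+o(1). \tag{20}
$$
The upper sign applies when the particle is at $k$, and $\theta^1=0$ if $y=y'$. The function $\theta^2$ is $-\theta^1$ evaluated at the second marks.

The weight $\Pi(1-\theta)$ is invariant under $\sigma$. By regularity and translation invariance, uniformly in $k$,
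$$
\mathbf E\,G=\mathbf E\,\theta G+o(1/L)\,\|G\|_\infty\qquad\text{whenever }G\circ\sigma=-G. \tag{21}
$$

*Step 2: local equilibrium.* Let $\Phi$ be a Lipschitz function of a fixed number of sites, and take $G=\Phi\circ\sigma-\Phi$. The factor $G$ cancels the singularity in (20), so $\mathbf EG=O(1/L)$. The exchange of the contents of two adjacent sites is $\sigma^0\sigma^1\sigma^2$. Hence moving the sites of $\Phi$ to other distinct sites, each by at most $\delta L$, changes $\mathbf E\Phi$ by $O(\delta)$.

Pass to a subsequence along which $L^{-1}\sum_k\delta_{(k/L,\omega_k)}$ converges in law to a random measure $dx\,\Gamma_x$. On the left of (15), replace each term by its average over all $r$-tuples of distinct sites in $(k,k+\delta L]$. The mean square error is $O(\delta)$. Indeed, in the expanded square the pairs with $|k-k'|\le2\delta L$ form a fraction $O(\delta)$, and the preceding estimate for $2r$ sites applies to all other pairs. Let $L\to\infty$ and then $\delta\to0$. Lebesgue's differentiation theorem gives (15) for Lipschitz $\Phi$, and uniform approximation gives it for continuous $\Phi$.

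*Step 3: independence of the two marks.* Let $X$ be a polynomial in empirical averages of smooth functions of $(k/L,\omega_k)$. Apply (21) to $\frac12(X+X\circ\sigma)G$, with $G$ bounded and $G\circ\sigma=-G$. This gives
$$
\mathbf E[X(1-\theta)G]=o(1/L)+O(\|X\circ\sigma-X\|_\infty). \tag{22}
$$
Take $\sigma^1$ and $G=\eta(k)\eta(k+1)(f(y_k)-f(y_{k+1}))g(\tilde y_k)$, where $f,g$ are polynomials and marks are indexed by sites. Then $\mathbf E[XG]=O(1/L)$. Average over $k$ against $\varphi$ and use (15). As $X$ is arbitrary, $\rho\,\Gamma(f(y)g(\tilde y))=\Gamma(f(y))\,\Gamma(g(\tilde y))$ for almost every $x$, where functions of marks vanish at $\emptyset$. This is the asserted form of $\Gamma$.

*Step 4: the equations.* Now let each empirical average in $X$ involve only one kind of mark. Then $X\circ\sigma-X=O(L^{-2})$. Take $G=\eta(k+1)f(y_{k+1})-\eta(k)f(y_k)$. Apply (22) with $\sigma^0$ on singly occupied bonds and $\sigma^1$ on doubly occupied bonds, and sum over $k$ against $\varphi$. By Step 3 such $X$ determine $\Gamma$. So (15) and (20) give, almost surely and in the weak sense,
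$$
(\rho\gamma(f))'=\chi\,[\gamma(yf)-\tilde m\gamma(f)]+\rho^2[\gamma(yf)-m\gamma(f)]-\rho^2\iint\frac{f(y)-f(y')}{y-y'}(E^2-yy')\,d\gamma\,d\gamma.
$$
The case $f=1$ is (16). It implies $|\rho'|\le2E\chi$, and since $\int\rho=\bar\rho$ we get $0<\rho<1$. Equation (17) follows for polynomials, and then for $C^1$ functions by approximation. The same argument with $\sigma^2$ treats $\tilde\gamma$. Smoothness follows by iterating the equations.

*Step 5: the constraints.* The last identity in (18) is the limit of $\prod_i\zeta(y_i)=1$.

For the second identity, pass every first mark to the next particle on the right. This bijection fixes $\eta$ and multiplies $\Pi$ by $\exp\sum_i(x_{i+1}-x_i)\ln\zeta(y_i)$, where $x_{N+1}=x_1+L$. So this exponential has expectation $1$. The exponent is bounded. Up to $o(1)$, it equals the average over sites of the first mark of the nearest particle to the left, minus $h$. Searching for that particle within $r$ sites only makes an error of at most $E$ times the density of empty blocks of length $r$. By (15) and $\min\rho>0$, the exponent therefore converges in law to $\int m-h$. Passing the marks to the left gives the opposite sign. Thus $\mathbf E\cosh(\int m-h)=1$, so $\int m=h$ almost surely.

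The spacing $|u_i-u_l|>E/L$ bounds the limiting density of marks in $(-E,E)$ by $(E^2-y^2)^{-1}$. Finally, (12) gives $L\lambda=-L^{-1}\sum_i(E^2-y_i^2)+o(1)$. This proves (19). ∎

### 4.3 Solution of the macroscopic equations

We need a lemma from complex analysis, proved in the Appendix. *Problem (P)* asks for a function on the upper half-plane $\mathbb H$ of the form
$$
p(z)=z-ah-2\int_{-E}^E\frac{\vartheta(y)\,dy}{z-y},\qquad0\le\vartheta\le1, \tag{23}
$$
such that $\Delta=2\cosh(p/2)$ extends to an entire function with $\Delta(\pm E)=2\cosh\frac12(aE\mp h)$. Square roots below are the branches on $\mathbb H$ that are positive for large positive $z$.

**Lemma 2.** *Suppose that (P) has a solution. Then it is unique, and $\int\vartheta=-\Lambda$.*

*(i) In the flat regime, $p=\sqrt{(z-ah)^2-4\bar\chi(E^2-h^2)}$.*

*(ii) In the elliptic regime, (5) has a unique solution, and $p=\sqrt{R(z)}\,\langle(z-y)^{-1}\rangle$. The real zeros of $\sinh^2(p/2)$ are simple zeros at the $e_i$ and one double zero $z_0\in(e_2,e_3)$. The $e_i$ depend smoothly on $E$, and $\partial_Ep=\ell/\sqrt R$, where $\ell(z)=2z\,\partial_E\Lambda+\text{const}$.*

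**Lemma 3.** *Let $(\rho,\gamma,\tilde\gamma)$ be as in Lemma 1, and put $j=\chi(m+\tilde m)$. Then $\vartheta$ gives a solution of (P). In the elliptic regime,*
$$
\int\chi\,dx\ge-\frac{\partial_E\Lambda}{2E}. \tag{24}
$$
*Suppose that equality holds in (24), or that we are in the flat regime. Then $(\rho,j)$ is a translate of $(\rho_*,c+v\rho_*)$, and the wave satisfies $\mathcal A_h=\Lambda$ and $\int j/\chi\,dx=2h$. In the elliptic regime $\rho_*$ is not constant.*

*Proof. Step 1: a spectral problem.* For $z\in\mathbb H$ put $S=z^2-E^2$ and
$$
\phi=\rho S\int\frac{\gamma(dy)}{z-y}=\rho\Big[z+m-\int\frac{E^2-y^2}{z-y}\gamma(dy)\Big],\qquad\tilde\phi=(1-\rho)\Big(\int\frac{\tilde\gamma(dy)}{z-y}\Big)^{-1}.
$$
Both have positive imaginary part, and so does $\Psi=\phi+\tilde\phi$.

With $f=1/(z-y)$ and $g=\gamma(f)$, equation (17) reads
$$
g'=\rho Sg^2+((1-2\rho)z-m)g-(1-\rho).
$$
Together with (16) and the equation for $\tilde\gamma$, this shows that $\phi$ and $-\tilde\phi$ solve the same Riccati equation
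$$
U'=U^2+\beta U-\chi S,\qquad\beta=(1-2\rho)z-\rho m-(1-\rho)\tilde m. \tag{25}
$$
In particular $\Psi'/\Psi=\phi-\tilde\phi+\beta$. This has integral zero, because $\Psi$ stays in $\mathbb H$. By (16) and (18), $\int\beta\,dx=az-h$. Therefore, by (18) and (19),
$$
p:=\int\Psi\,dx=\int(2\phi+\beta)\,dx
$$
has the form (23).

Let $\mathsf M(x,z)$ be the transfer matrix from $x$ to $x+1$ of the system
$$
\mathbf u'=\begin{pmatrix}-\beta/2&-1\\-\chi S&\beta/2\end{pmatrix}\mathbf u. \tag{26}
$$
It is entire in $z$, and real for real $z$. By (25) it has the eigenvectors $(1,\phi)$ and $(1,-\tilde\phi)$, with eigenvalues $e^{-p/2}$ and $e^{p/2}$. Hence
$$
\operatorname{tr}\mathsf M=2\cosh(p/2),\qquad\Psi\,\mathsf M_{12}=-2\sinh(p/2). \tag{27}
$$
At $z=\pm E$ the system is triangular, and the trace is $2\cosh\frac12(aE\mp h)$. So $p$ solves (P).

*Step 2: the flat regime.* By (27) and Lemma 2, $p/\Psi$ extends to a meromorphic function of $z$ that is real on $\mathbb R$. It has no non-real poles. A real pole can occur only when equality holds in (4), at $z=ah$, where $p=2\pi i$. But $\operatorname{Im}(1/\Psi)<0$ on $\mathbb H$, so a pole of $1/\Psi$ must be simple with real residue. This is incompatible with $p/\Psi$ being real. Thus $p/\Psi$ is entire and tends to $1$ at infinity, so $\Psi=p$.

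Now $\phi=(p-\beta)/2$, and (25) at $z=\pm E$ gives $2\beta'=\beta^2-p(\pm E)^2$. Periodic solutions of an autonomous scalar equation are constant. Hence $\beta(\cdot,\pm E)$ are constant, and so is $\rho$. Then (16) and (18) give $m=\tilde m=h$.

*Step 3: a sum rule in the elliptic regime.* By Lemma 2, the function $B=\sinh(p/2)/((z-z_0)\sqrt R)$ is entire, real on $\mathbb R$, and has no real zeros. Consequently
$$
P(x,z):=\frac{(z-z_0)\sqrt R}{\Psi}=-\frac{\mathsf M_{12}}{2B}
$$
is entire in $z$. Since $\Psi\sim z$ at infinity, it is a monic quadratic polynomial. The residue of $1/\Psi$ at $z_0$ is non-negative and $\sqrt{R(z_0+i0)}<0$, so $P(x,z_0)\le0$.

Replace $E$ by $E'$ in the factor $S$ of (26), keeping $\rho$ and $\beta$ fixed, and call the resulting trace $\hat\Delta(z,E')$. Let $\Delta(z,E')$ belong to the solution of (P) for $E'$. These two functions agree when $E'=E$, and also when $z=\pm E'$. Hence their $E'$-derivatives at $E'=E$ agree at $z=\pm E$. These derivatives are
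$$
\partial_{E'}\hat\Delta=2E\int\chi\,\mathsf M_{12}\,dx=-4EB\int\chi P\,dx,\qquad\partial_{E'}\Delta=B\,(z-z_0)\,\ell.
$$
So the quadratic polynomial $4E\int\chi P\,dx+(z-z_0)\ell$ is a multiple of $z^2-E^2$. Comparing leading coefficients and setting $z=z_0$ gives
$$
\int\chi\,P(x,z_0)\,dx=(z_0^2-E^2)\Big(\int\chi\,dx+\frac{\partial_E\Lambda}{2E}\Big).
$$
Since $|z_0|<E$, this proves (24). Equality forces $P(\cdot,z_0)\equiv0$.

*Step 4: the case of equality.* Now $\Psi=\sqrt R/(z-d(x))$ for some function $d$. Expansion at infinity gives $d=v+\rho m-(1-\rho)\tilde m$, so $d$ is real and smooth. From $p=\int\Psi\,dx$ we get
$$
\int\frac{dx}{z-d(x)}=\Big\langle\frac1{z-y}\Big\rangle.
$$
Hence $d$ takes values in $[e_2,e_3]$ and is not constant on any interval.

Put $Q=(z-d)(\phi-\tilde\phi)$. The formula for $\Psi'/\Psi$ gives $Q=d'-(z-d)\beta$, a quadratic in $z$ with leading coefficient $2\rho-1$. Equation (25) gives $Q'=2(z-d)(\phi\tilde\phi-\chi S)$. Since $R-Q^2=4(z-d)^2\phi\tilde\phi$, we obtain
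$$
R-Q^2=2(z-d)Q'+4\chi S(z-d)^2. \tag{28}
$$
At $z=d$ this says $d'^2=R(d)$. So $d''=R'(d)/2$ on the dense set where $d'\ne0$, and hence everywhere. Thus $d$ is a translate of the function in Section 2.3.

At $z=\pm E$, (28) reads $2(z-d)Q'=R-Q^2$, where $z-d$ does not vanish. After a change of variable this is an autonomous scalar equation, so $Q(\cdot,\pm E)$ is constant. Integrating $Q/(z-d)=d'/(z-d)-\beta$ identifies the constant as $w(\pm E)$. Hence $Q=(2\rho-1)S+w(z)$. Setting $z=d$ gives the profile (7).

Next compare the coefficients of $1/z$ in
$$
Q/\sqrt R=2\phi/\Psi-1=2\rho-1+2j/z+O(z^{-2}).
$$
This gives $2j=w_1+v(2\rho-1)$, that is, $j=c+v\rho$. If $\rho$ were constant, then $j$, $m=\tilde m$ and $d$ would be constant, which is false.

*Step 5: the value of the functional.* Equation (17) with $f=y$ gives $\gamma(E^2-y^2)=(1-\rho)(E^2-m^2)-m'$. Multiply by $\rho$, integrate and use (16). This yields
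$$
\Lambda=-\int\vartheta\,dy=\int\chi\,(m\tilde m-E^2)\,dx.
$$
Since $j+\rho'=2\chi m$, the wave has
$$
\mathcal A_h=\int\big[(h-E)j-\chi(m-E)^2\big]dx=\Lambda+\int j\,(h-m)\,dx.
$$
The last integral vanishes by $j=c+v\rho$ and (18). Finally, $\int j/\chi=\int(m+\tilde m)=2h$. ∎

### 4.4 Proofs of Theorems 2 and 3

#### 4.4.1 Proof of Theorem 3(a)

The sequence $\nu^*$ is regular. Lemmas 1–3 therefore show that (P) has a solution for all parameter values, and that $L\lambda\to\Lambda$ for integer $K$. By (14), $Z_L(h_L^*)=L\lambda+O(1/T)$ for every initial law.

Both $Z_L$ and $L\lambda$ are convex functions of the real parameter $h_L$. They converge along every sequence of grid points $E(1-2K/L)$ with a limit in $(-E,E)$. So they are locally bounded and locally Lipschitz, uniformly in $L$. Convergence for arbitrary $h_L\to h$ follows. ∎

#### 4.4.2 Laws of small entropy

Let $\mathbb P^*$ be the process with generator $\mathcal L^*$ and the same initial law as $\mathbb P$. Its density with respect to $\mathbb P$ at microscopic time $t$ is $e^{s_KJ(t)-\lambda t}\psi(\eta_t)/\psi(\eta_0)$. By (14), relative entropies on the macroscopic interval $[0,T]$ satisfy
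$$
\Big|\frac{H(\mathbb Q|\mathbb P^*)}{LT}-\frac{H(\mathbb Q|\mathbb P)}{LT}-(E-h_L^*)\frac{\mathbb E_{\mathbb Q}J^L_T(1)}T-L\lambda\Big|\le\frac{2E}T. \tag{29}
$$

**Lemma 4.** *If $T\to\infty$ and $H:=H(\mathbb Q_L|\mathbb P^*)=o(LT)$, then $\mathbb Q_L$ follows the wave, and $J^L_T(1)/T\to\bar\jmath(h)$ in $L^1(\mathbb Q_L)$.*

*Proof.* Let $\nu=F\nu^*$ be the time average of the one-time marginals of $\mathbb Q_L$. We use the entropy inequality $\mathbb E_{\mathbb Q}X\le H+\ln\mathbb E^*e^X$ three times.

*Regularity.* Take $f=\sqrt{1+F}$. By (14), $0\le\ln f\le CL$. Under $\mathbb P^*$, the process $\frac{f(\eta_t)}{f(\eta_0)}\exp(-\int_0^t\mathcal L^*f/f)$ is a martingale of mean one. Hence
$$
\nu(-\mathcal L^*f/f)\le\frac{H+CL}{L^2T}=o(1/L).
$$
The left side equals $\nu^*(-f\mathcal L^*f)+\nu^*(\mathcal L^*f/f)$, and the last term is at least $\nu^*(\mathcal L^*\ln f)=0$. Thus
$$
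\sum_k\nu^*\big[(f(\eta^{k,k+1})-f(\eta))^2\big]=o(1/L).
$$
An exchange changes $\nu^*$ by a factor of at most $q^2$. The Cauchy–Schwarz inequality now shows that $\nu$ is regular. So is its average over translations, to which we apply Lemma 1.

*Equality in (24).* Let $E'$ be close to $E$, and put $\delta=2\cosh(E'/L)-2\cosh(E/L)$. By (1), $M-\delta b$ is the weighted generator with field $E'$ and the same $\alpha$. Take $X=-\delta\int_0^{L^2T}b(\eta_t)\,dt$. The Feynman–Kac formula, (14) and Theorem 3(a) give
$$
-(E'^2-E^2)\,\nu(b)/L\le\Lambda(E',h)-\Lambda(E,h)+o(1).
$$
By (15), $\nu(b)/L\to\mathbf E\int\chi$ along the subsequence. In the elliptic regime, letting $E'\to E$ from both sides gives $\mathbf E\int\chi=-\partial_E\Lambda/(2E)$. So equality holds in (24) almost surely.

In both regimes, then, every limit $(\rho,j)$ is a translate of $(\rho_*,c+v\rho_*)$. In particular, under $\nu$ the empirical density approaches the set of translates of $\rho_*$.

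*Dynamics.* Fix $\varphi=\varphi_n$. Under $\mathbb P^*$, the drift $D(\eta)$ of $J^L_t(\varphi)$ is, up to $O(1/L)$, the conditional expectation given $\eta$ of
$$
\sum_k\varphi(k/L)\Big[\eta(k)-\eta(k+1)+\frac{\eta(k)(1-\eta(k+1))\,y_k+\eta(k+1)(1-\eta(k))\,y_{k+1}}L\Big].
$$
By (15), this sum converges jointly with the density to
$$
\int\varphi\,(2\chi m-\rho')\,dx=\int\varphi\,j\,dx=\int\varphi\,(c+v\rho)\,dx.
$$
The sum is bounded. Therefore
$$
\nu\Big(\Big|D-c\int\varphi\,dx-v\rho^L(\varphi)\Big|\Big)\to0. \tag{30}
$$
Averaging $\nu$ over translations was harmless, because the integrand is translation invariant.

The martingale part $\mathcal N$ of $J^L(\varphi)$ has jumps of size $L^{-2}$ at total rate $O(L^3)$. Let $O_i$ be its oscillation on $[i,i+1]\cap[0,T]$. The exponential martingale and Doob's inequality give $\mathbb E^*_\eta e^{\delta LO_0}\le Ce^{C\delta^2L}$ for all $\eta$ and $0<\delta\le1$. Take $X=\delta L\sum_iO_i$ and use the Markov property. We get $\limsup T^{-1}\mathbb E_{\mathbb Q}\sum_iO_i\le C\delta$. As $\delta$ is arbitrary, this limit is zero.

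Together with (30) for $n=0$, this proves the $L^1$ convergence. For general $n$ it gives
$$
J^L_{t_0+t}(\varphi)-J^L_{t_0}(\varphi)=\int_0^t\Big(c\int\varphi\,dx+v\rho^L_{t_0+t'}(\varphi)\Big)dt'+o(1)
$$
in probability, uniformly in $t\le\tau$. By conservation of particles, the increments of $\rho^L(\varphi_n)$ are $L(e^{2\pi in/L}-1)$ times those of $J^L(\varphi_n)$. Gronwall's lemma then yields $\rho^L_{t_0+t}(\varphi_n)=e^{2\pi invt}\rho^L_{t_0}(\varphi_n)+o(1)$. Since $\rho^L_{t_0}$ is close to a translate of $\rho_*$, the law $\mathbb Q_L$ follows the wave. ∎

#### 4.4.3 The remaining assertions

*Theorem 2(a).* The proof of Lemma 4 with $\mathbb Q_L=\mathbb P^*$ produces a limit to which the second part of Lemma 3 applies. This proves (a), and shows that the wave attains $\Lambda$.

*Theorem 2(b).* Given a history $(\rho,j)$, put $\mathcal E=(j+\partial_x\rho)/(2\chi)$. Let $\mathbb Q$ be the exclusion process whose rates across the bond $(k,k+1)$ at macroscopic time $t$ are $e^{\pm\mathcal E(k/L,t)/L}$. Start $\mathbb Q$ and $\mathbb P$ from a configuration approximating $\rho(\cdot,0)$.

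We use the hydrodynamic limit for this process [2, Section 3.1]. It states that for fixed $T$ the empirical density and current converge to $(\rho,j)$. Its proof also shows that $\eta(k)\eta(k+1)$ may be replaced by $\rho^2$ in space-time averages.

Up to $O(1/L)$, the quantities $\mathbb E_{\mathbb Q}J^L_T(1)/T$ and $H(\mathbb Q|\mathbb P)/(LT)$ are the expected space-time averages of $(\eta(k)-\eta(k+1))^2$ multiplied by $\mathcal E$ and by $\frac12(\mathcal E-E)^2$, respectively. They therefore converge to the averages of $j$ and of $\chi(\mathcal E-E)^2$. Now (29) and $H(\mathbb Q|\mathbb P^*)\ge0$ give $\mathcal A_h^T\le\Lambda+2E/T$. For a periodic history, letting $T\to\infty$ gives $\mathcal A_h\le\Lambda$.

Suppose that $\mathcal A_h=\Lambda$. Let $T_L\to\infty$ so slowly that the convergences above persist. Then (29) gives $H(\mathbb Q|\mathbb P^*)=o(LT)$. By Lemma 4 the process follows the wave. It also follows the periodic history $(\rho,j)$, which must therefore be a translate of the wave.

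*Theorem 3(b).* For the weighted law $\mathbb Q$, the mean current $\mathbb E_{\mathbb Q}J^L_T(1)/T=Z_L'(h_L)$ is bounded by Section 4.4.1. Moreover,
$$
\frac{H(\mathbb Q|\mathbb P)}{LT}=(h_L-E)Z_L'(h_L)-Z_L(h_L).
$$
By (29) and Theorem 3(a), Lemma 4 applies.

*Theorem 2(c).* Lemma 4 also gives $Z_L'(h_L)\to\bar\jmath(h)$ whenever $h_L\to h$. So $Z_L'\to\bar\jmath$ locally uniformly, $\bar\jmath$ is continuous and non-decreasing, and $\partial_h\Lambda=\bar\jmath$.

Suppose that $\bar\jmath(h)=\bar\jmath(h')$. Then $\Lambda$ is affine between $h$ and $h'$, so the wave for $h'$ also maximizes $\mathcal A_h$. By (b) the two waves are translates, and $\int j/\chi=2h$ gives $h=h'$. Near $h=\pm E$ we have $\bar\jmath=2h\bar\chi$, which determines the range.

*Theorem 3(c).* The upper bound on $\mathbb P(A_L)$ is Chebyshev's inequality. For $h'<h$, the law weighted with parameter $h'$ concentrates on paths with mean current near $\bar\jmath(h')<\bar\jmath(h)$. Hence
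$$
\liminf\,(LT)^{-1}\ln\mathbb P(A_L)\ge\Lambda(E,h')+(E-h')\,\bar\jmath(h').
$$
Letting $h'\uparrow h$ gives the lower bound.

For $\mathbb Q=\mathbb P(\cdot\mid A_L)$ we have $H(\mathbb Q|\mathbb P)=-\ln\mathbb P(A_L)$ and $\mathbb E_{\mathbb Q}J^L_T(1)\le\bar\jmath(h)T$. Since $E-h_L^*>0$, (29) gives $H(\mathbb Q|\mathbb P^*)=o(LT)$. Lemma 4 completes the proof. ∎

## Appendix

We prove Lemma 2. Up to a change of variable, the formula for $p$ in part (ii) is the one proposed in [15, Eq. (58)].

*The function $p$ is a conformal map.* Under $2\cosh(\cdot/2)$, the preimage of a small disc has uniformly small components. Since $\Delta$ is entire, $p$ therefore extends continuously to $\mathbb R$. There $\operatorname{Im}p=2\pi\vartheta\in[0,2\pi]$ and $\Delta$ is real. It follows that
$$
p(\mathbb R)\subset\mathbb R\cup[0,2\pi i]\cup(\mathbb R+2\pi i).
$$
The set $p(\mathbb R)$ is connected, $p$ is real outside $[-E,E]$, and $p(z)\sim z$. So $p(\mathbb R)=\mathbb R\cup\mathcal H$. Here $\mathcal H$ is either a segment $[0,ir]$ with $0\le r\le2\pi$, or the segment $[0,2\pi i]$ together with a horizontal bar through $2\pi i$.

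By the argument principle, the number of preimages is constant on the connected set $\mathbb H\setminus\mathcal H$. It equals $1$ near infinity. This set is dense and $p$ is open, so $p$ is injective. Thus $p$ maps $\mathbb H$ conformally onto $\mathbb H\setminus\mathcal H$, and $p(y)$ runs once along the boundary as $y$ increases. In particular $p(\pm E)=\pm|aE\mp h|$, and $p^2$ is analytic near $\pm E$.

The function $(p^2-(az-h)^2)/(z^2-E^2)$ is bounded near $\pm E$, and equals a constant plus $O(z^{-2})$ at infinity. Cauchy's theorem gives
$$
\int_{-E}^E\frac{\operatorname{Re}p\ \operatorname{Im}p}{E^2-y^2}\,dy=0. \tag{31}
$$
So a bar, if present, extends to both sides of $2\pi i$. On its preimage, $\operatorname{Re}p$ is first negative and then positive.

*Uniqueness.* Let $U$ be the primitive of $\operatorname{Re}p/(E^2-y^2)$ on $(-E,E)$ that vanishes where $p$ ascends the vertical segment. This segment is non-trivial, as the next paragraph shows. By (31) and the order in which the boundary is traversed, $U\ge0$ where $\vartheta<1$, and $U\le0$ where $\vartheta>0$.

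For two solutions, the function $(p_1-p_2)/(E^2-z^2)$ is $O(z^{-3})$ at infinity and $O(|z\mp E|^{-1/2})$ near $\pm E$. Choose a primitive $\Xi$ with real part $U_1-U_2$ on $(-E,E)$. Green's formula gives
$$
\iint_{\mathbb H}|\Xi'|^2=2\pi\int_{-E}^E\frac{(U_1-U_2)(\vartheta_1-\vartheta_2)}{E^2-y^2}\,dy\le0.
$$
Hence $p_1=p_2$.

*The flat regime.* Without a bar, the conformal map is $p=\sqrt{(z-ah)^2-r^2}$. The value at $E$ forces $r^2=4\bar\chi(E^2-h^2)>0$. This function solves (P) exactly when $r\le2\pi$, which is (4). Its expansion at infinity gives $\int\vartheta=r^2/4=-\Lambda$.

*The elliptic regime.* Now there must be a bar. Let $e_1<\dots<e_4$ be the preimages of the four right-angled corners, and let $z_0$ be the preimage of $2\pi i$ on the upper side of the bar. The local behaviour of a conformal map at these points gives the stated zeros of $\sinh^2(p/2)$.

The function $p/\sqrt R$ is $O(1/z)$. It is real on $\mathbb R$ except on $(e_2,e_3)$, where its imaginary part is $-2\pi/\sqrt{|R|}$. Cauchy's formula gives
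$$
p=\sqrt R\,G_1,\qquad G_1(z)=\langle(z-y)^{-1}\rangle. \tag{32}
$$
The expansion at infinity and the values at $\pm E$ yield (5), and show that $-\int\vartheta$ is given by (6).

Conversely, define $p$ by (32) for any $e_1<\dots<e_4$. Put $\varpi(y)=((y-e_1)(e_4-y))^{-1/2}$. Near $[e_2,e_3]$ we have
$$
p=2\pi i+\sqrt R\,G_2,\qquad G_2(z)=2\int_{e_2}^{e_3}\frac{\varpi(y)-\varpi(z)}{z-y}\,\frac{dy}{\sqrt{(y-e_2)(e_3-y)}}.
$$
On their domains, $G_1$ and $G_2$ are analytic in $z$ and in the $e_i$. It follows that $\cosh(p/2)$ and $\sqrt R\,p'$ are entire. So is $\ell=\sqrt R\,\dot p$, for any variation $\dot e$ of the endpoints.

Suppose that (5) holds. Then $p=z-ah+O(1/z)$, the function $\sqrt R\,p'$ is a monic quadratic, and (31) holds as before. Hence $\operatorname{Re}p$ vanishes at $e_2$, at $e_3$ and at a point between them. By Rolle's theorem, both zeros of the quadratic lie in $(e_2,e_3)$. So $\operatorname{Im}p$ is monotone on $[e_1,e_2]$ and on $[e_3,e_4]$, and it stays in $[0,2\pi]$. Thus $p$ solves (P), and the solution of (5) is unique.

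*Dependence on $E$.* Let $\dot e$ lie in the kernel of the linearization of (5) at fixed $E$. The first two equations give $\dot p=O(1/z)$, so $\ell$ is affine. The last two give $2G_1(\pm E)\,\ell(\pm E)=0$, so $\ell=0$. But $\ell(e_i)=-\dot e_i\,(\sqrt R\,p')(e_i)$, and the last factor is non-zero. Hence $\dot e=0$.

The implicit function theorem now gives a smooth family of solutions for nearby $E$. They satisfy $-E\le e_1$ and $e_4\le E$, because (5) forces $R(\pm E)\ge0$. Along this family, $p=z-ah+2\Lambda/z+O(z^{-2})$. Therefore $\sqrt R\,\partial_Ep$ is affine with leading coefficient $2\partial_E\Lambda$. ∎
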